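# The line shape of electric field fluctuations in the dilute two-dimensional Coulomb fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine rigorously the electric field structure factor of the two-dimensional lattice Coulomb fluid with singly occupied sites, at small fugacity and any temperature above the zero-density BKT point. Matching upper and lower bounds hold at every wavevector, uniformly in system size. In the poor electrolyte we prove the anomalous power law of Everts and Koch, with its exact amplitude. At the correlation transition the law acquires a logarithm. After coarse-graining, both laws also hold in the canonical ensemble. Along a lattice axis the line is exactly a positive mixture of Lorentzians.

## 1. Introduction

The structure factor of the electric field records how a Coulomb fluid screens on each length scale. In two dimensions its shape is unusual, because the logarithmic potential binds pairs of every size. We take $k_B=1$, $\epsilon_0=1/2\pi$, unit charges and unit lattice spacing. The Berezinskii–Kosterlitz–Thouless (BKT) transition of the dilute fluid then lies at $T_{\rm KT}=1/4$.

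Zittartz and Huberman [1] (ZH) and Everts and Koch [2] (EK) predicted that the conducting phase changes character at $T_2=1/2$. Above $T_2$ the structure factor should be of Debye–Hückel type. Below it, in the 'poor electrolyte', EK found diagrammatically a tail $|q|^{-2/\nu}$, cut off at a wavevector of order $n^{\nu/2}$. Here $n$ is the density and $\nu=T/[2(T-T_{\rm KT})]$. Gray, Bramwell and Holdsworth [3] (GBH) simulated the lattice fluid and found data consistent with this law, although finite size effects obscured the small wavevectors. They also reported an empirical multi-Lorentzian form, and an inequivalence of ensembles in the poor electrolyte.

To our knowledge the EK law has not been proved. Exponential screening is known at high temperature [4] and, for unrestricted integer charges with zero core energy, above the BKT point of the Villain model [5]. These results do not give a line shape. For point particles the correlations are known exactly at the single temperature $T_2$ [6], and elsewhere there are non-rigorous short-distance expansions [7]. Boursier and Serfaty [8] obtain the free energy and multipole numbers of the dilute continuum fluid. Rigorous sine-Gordon renormalisation reaches all $T>1/4$ when there is an infrared cutoff [9].

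Here we prove the line shape for all $T>1/4$, with no such cutoff. The upper bound uses a truncated flow equation for the force, an idea of Gubinelli and Meyer [10]. Meyer [11] extended its perturbative part to all $T>1/4$, but large fields restrict that construction to $T>7/24$ and finite volume. We control large fields by Gaussian domination [12]. The lower bound comes from inserting dipoles in the local field representation of Maggs and Rossetto [13].

Section 2 defines the model, section 3 gives the results and section 4 discusses them. The proofs are in the appendices.

## 2. Theory

Charges $\rho_x\in\{0,\pm1\}$ occupy the sites of an $L\times L$ torus, with $L$ even. The flux $\mathcal E=\epsilon_0E$ lives on the bonds. Relative to Lebesgue measure on each affine space $\{\nabla\cdot\mathcal E=\rho\}$, the Gibbs weight is

$$y^{\sum_x\rho_x^2}\exp\Big(-\frac b2\sum\mathcal E^2\Big),\qquad b=\frac{2\pi}{T}. \tag{1}$$

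Here $y=e^{-\epsilon/T}$ and $\epsilon$ is the core energy. The fugacity of GBH is $ye^{-\pi/4T}$. The divergence-free part of $\mathcal E$ is Gaussian and independent of the charges. The charges are neutral and interact through $b/\lambda(q)$, where $\lambda(q)=4-2\cos q_1-2\cos q_2$.

Let $\Sigma(x)=L^{-2}\sum_v\langle\rho_v\rho_{v+x}\rangle$, with Fourier transform $\hat\Sigma(q)$. Gauss' law gives the longitudinal structure factor,

$$S^{\rm L}(q)=2\pi T\,\chi(q),\qquad \chi(q)=\frac{b\,\hat\Sigma(q)}{\lambda(q)}. \tag{2}$$

Single occupancy implies, in any ensemble, the sum rule

$$L^{-2}\sum_q\hat\Sigma(q)=n. \tag{3}$$

The natural parameters are

$$\alpha=\frac1{2T}<2,\qquad \nu=\frac1{2-\alpha},\qquad m=y^{\nu}. \tag{4}$$

The Boltzmann factor of an isolated neutral pair is [14]

$$B(x)=\exp\Big(-b\int\frac{1-\cos q\cdot x}{\lambda(q)}\frac{d^2q}{4\pi^2}\Big)=\Big(\frac{r_0}{|x|}\Big)^{2\alpha}\big[1+O(|x|^{-2})\big], \tag{5}$$

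where $r_0=e^{-\gamma_E}/\sqrt8$ and $\gamma_E$ is Euler's constant.

We use the sine-Gordon transformation. Let $\phi$ be Gaussian with covariance $b/\lambda$ on the nonzero modes, plus an independent constant uniform on $[0,2\pi)$. Summing over the charges gives $\phi$ the weight $\prod_x(1+2y\cos\phi(x))$, which is positive for $y<1/2$. For $x\ne0$,

$$\Sigma(x)=-\langle u(\phi(0))\,u(\phi(x))\rangle,\qquad u(\phi)=\frac{2y\sin\phi}{1+2y\cos\phi}. \tag{6}$$

Let $X$ be centred, jointly Gaussian with the free field, and independent of the uniform constant. Undoing the transformation gives Gaussian domination [12]:

$$\langle e^X\rangle=e^{{\rm Var}\,X/2}\Big\langle\cos\sum_x\rho_x\,{\rm Cov}(X,\phi(x))\Big\rangle\le e^{{\rm Var}\,X/2}. \tag{7}$$

Var and Cov refer to the free field. Thus the interacting moments obey $\|X\|_p\lesssim({\rm Var}\,X)^{1/2}$. Expanding (7) to second order and using $\langle X^2\rangle\ge0$ gives $\chi\le1$.

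Unless stated otherwise, $T>1/4$ is fixed, $y\le y_0(T)$ is small and $L\ge L_0(T,y)$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $y$, $L$, $x$ or $q$. Wavevectors are those of the torus, taken in $[-\pi,\pi]^2$.

## 3. Results

The first result gives the whole line up to constant factors.

**Theorem 1.** *For every $q\neq0$ we have $\chi(q)\asymp f(|q|/m)$, where*

$$f(k)=\begin{cases}(1+k)^{-2},&T>1/2,\\ (1+k)^{-2}\ln(2+k),&T=1/2,\\ (1+k)^{-2/\nu},&1/4<T<1/2.\end{cases} \tag{8}$$

In **regime (i)**, $T>T_2$, Eq. (3) then gives $n\asymp m^2$. So $m$ is of the order of the inverse Debye length $\kappa=\sqrt{bn}$, and the line has the Debye–Hückel shape up to constants.

In **regime (ii)**, the poor electrolyte, and at its upper boundary, we obtain exact asymptotics in every direction of $q$.

**Theorem 2.** *(a) If $1/4<T<1/2$, there is $\gamma>0$ such that for all $|q|\ge m$,*

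$$\chi(q)=\frac{2by^2}{\lambda(q)}\,\Phi(q)\,\big[1+O\big((m/|q|)^\gamma\big)\big],\qquad \Phi(q)=\sum_{x\in\mathbb Z^2}(1-\cos q\cdot x)B(x). \tag{9}$$

*In particular, for $m\ll|q|\ll1$,*

$$\chi(q)\simeq A\Big(\frac m{|q|}\Big)^{2/\nu},\qquad A=\frac{32\pi^2\alpha\,\Gamma(2-\alpha)}{(\alpha-1)\,\Gamma(\alpha)}\Big(\frac{e^{-2\gamma_E}}{32}\Big)^{\alpha}. \tag{10}$$

*(b) If $T=1/2$, then as $|q|/m\to\infty$,*

$$\chi(q)\simeq2\pi^2e^{-2\gamma_E}\,\frac{m^2\ln(|q|/m)}{\lambda(q)}. \tag{11}$$

Eq. (9) says that the independent-pair approximation, of the kind used by ZH, is asymptotically exact for $|q|\gg m$. Averaging it over $q$ gives $n\simeq2y^2\sum_{x\ne0}B(x)$. Hence $m\asymp n^{\nu/2}$, which is the EK scale.

All three forms in (8) originate in one real-space law.

**Theorem 3.** *Let $\delta=\min(2\alpha,1-\alpha/2)$. For $1\le|x|\le1/m$,*

$$\Sigma(x)=-2y^2B(x)\,\big[1+O\big((m|x|)^\delta\big)\big]. \tag{12}$$

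*The estimate is uniform for $T$ in compact subsets of $(1/4,\infty)$.*

Nothing happens to (12) at $T_2$. The line shape changes there because $\sum_xB(x)$ starts to converge.

To compare ensembles we coarse-grain at resolution $m$. Fix a smooth radial function $\psi$, supported in the unit disc, with $\psi(0)=1$ and non-negative Fourier transform. Put

$$\bar\Sigma(q)=\sum_x\psi(mx)\,\Sigma(x)\cos q\cdot x. \tag{13}$$

**Theorem 4.** *Consider any sequence of charge distributions whose density relative to the grand canonical one is at most $e^{o(L^2)}$. For large $L$ it satisfies (12), and $b\bar\Sigma/\lambda$ satisfies (9)–(11).*

This covers the canonical ensemble at the most probable particle number, where the relative density is at most $L^2+1$. It also covers the discrete winding sectors of the GBH algorithm, which reweight the charges by a factor bounded above and below. The two ensembles therefore share the exponent and the amplitude.

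Eq. (3) is a further constraint, valid at every fugacity. A canonical structure factor lying below the grand canonical one across the whole zone, as GBH report at $T=0.3$, is impossible at equal densities.

Finally, the multi-Lorentzian form is exact. Write $\lambda_1=2-2\cos q_1$.

**Proposition 5.** *Let $T>0$ and $y<1/2$, with any even $L$. For each $q_2$ there is a finite positive measure $\mu_{q_2}$ on $[0,\infty]$ such that, for $q_1\ne0$,*

$$\hat\Sigma(q_1,q_2)=\hat\Sigma(0,q_2)+\int\frac{(4+s)\lambda_1}{s+\lambda_1}\,\mu_{q_2}(ds). \tag{14}$$

*In particular, $\chi(q_1,0)=b\int(4+s)(s+\lambda_1)^{-1}\mu_0(ds)$.*

## 4. Discussion

Theorem 1 establishes underscreening in the poor electrolyte. The line has lost half its height by $|q|=O(m)$, while $m/\kappa\asymp n^{(\nu-1)/2}$ tends to zero. The transverse structure factor is exactly $2\pi T$, so the contrast of a pinch point is $1-\chi$. By (10), this contrast is recovered away from the centre more slowly than Lorentzian broadening would suggest.

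The sum rule also bears on the fitting form $\chi=\eta^2/(\eta^2+\lambda)$ of GBH, in which $\eta^2=\kappa^2(1+F)$. Eq. (3) requires the zone average of $\lambda\eta^2/(\eta^2+\lambda)$ to equal $\kappa^2$. This average is less than $\eta^2$ and tends to 4 as $\eta\to\infty$. A fit that respects (3) therefore has $F>0$, and $F$ diverges where $n=2T/\pi$, even if $\chi$ is smooth. We have not checked whether this explains the divergence that GBH see near $T=0.5$.

Our results have three limits. They need small $y$, whereas the simulations have $y=1$, so they do not address the shift of $T_{\rm KT}$ or the insulating phase. For $|q|\lesssim m$ they give $\chi\asymp1$, but neither the Stillinger–Lovett value $\chi(0^+)=1$ nor exponential screening. And Theorem 4 compares the ensembles to leading order only.

## Appendix A. The Lorentzian representation

This is the standard transfer matrix argument for reflection positive models [15]. Give the field a small mass, which we remove at the end. Removing it restores neutrality.

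The column-to-column transfer operator is a Gaussian kernel, multiplied on both sides by the same positive function. It is trace class, with eigenvalues $\tau_i>0$. Hence for $0\le k\le L$,

$$\sum_{x_2}e^{iq_2x_2}\big\langle u(\phi(0))\,u(\phi(k,x_2))\big\rangle=\sum_{i,j}c_{ij}\,\tau_i^{L-k}\tau_j^k,\qquad c_{ij}\ge0.$$

The left side is symmetric under $k\to L-k$. It is therefore a positive combination of sequences $r^k+r^{L-k}$ with $0<r\le1$.

For $r<1$, the Fourier transform of such a sequence is a positive multiple of $1/(s+\lambda_1)$, where $s=(1-r)^2/r$. For $r=1$ it is supported at $q_1=0$. By (6), $\hat\Sigma$ is a constant minus the transform of $\langle uu\rangle$. Subtracting the value at $q_1=0$ gives (14), with $r=1$ contributing at $s=0$.

Setting $q_1=\pi$ bounds the total mass of $\mu_{q_2}$. So (14) survives the massless limit, by compactness. The last assertion follows from $\hat\Sigma(0)=0$. ∎

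Consequently $\hat\Sigma$ is nondecreasing in $|q_1|$, and $\hat\Sigma/\lambda_1$ is nonincreasing in $|q_1|$. The same holds for $q_2$. For $q\in[0,\pi]^2$ and $k\in[0,\pi/2]^2$ this gives

$$\hat\Sigma(q+k)\ge\cos^2(k_1/2)\cos^2(k_2/2)\,\hat\Sigma(q). \tag{A1}$$

The cosines allow for a component that passes $\pi$ and is reflected back.

## Appendix B. The real-space law

### B.1 Decomposition into scales

We use Bauerschmidt's finite range decomposition [16]. Take an even Schwartz function $\varphi\ge0$ with $\varphi(0)>0$ and $\int_0^\infty s\varphi(s)\,ds=1$, whose Fourier transform is supported in $[-1,1]$. Write $\lambda=8\sin^2(\vartheta/2)$ with $0\le\vartheta\le\pi$. For $t\ge1$ let $\dot C_t$ have the symbol

$$\frac b2(t-1)\sum_{j\in\mathbb Z}\varphi\big((t-1)(\vartheta-2\pi j)\big),$$

and put $C_{s,t}=\int_s^t\dot C_{t'}\,dt'$. Since $\sum_j(\vartheta-2\pi j)^{-2}=2/\lambda$, the symbol of $C_{1,\infty}$ is $b/\lambda$.

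By Poisson summation, $\dot C_t$ is a polynomial in $\lambda$ of degree less than $t$. Its kernel therefore vanishes for $|x|\ge t$. The decay of $\varphi$ and the expansion $\vartheta=|q|/\sqrt2+O(|q|^3)$ give

$$|\nabla^j\dot C_t(x)|\lesssim t^{-1-j},\qquad \dot C_t(0)=\frac{2\alpha}t+O(t^{-2}),\qquad \hat C_{1,t}(q)\gtrsim\frac1{\lambda+t^{-2}}\quad(t\ge2). \tag{B1}$$

Let $\phi_{1/m}$ have covariance $C_{1/m,\infty}$ on the nonzero modes, plus a uniform constant. Define $\phi_t$ for $1\le t\le1/m$ by adding independent increments $\phi_s-\phi_t$ of covariance $C_{s,t}$. Then $\phi_1$ is the field of section 2, modulo constants in $2\pi\mathbb Z$.

We write $\mathbb E_{s,t}$ for Gaussian convolution with $C_{s,t}$. Brackets $\langle\cdot\rangle$ and norms $\|\cdot\|_p$ refer to the interacting measure. By (7),

$$\|\nabla^j\phi_t(x)\|_p\lesssim t^{-j},\qquad1\le j\le4. \tag{B2}$$

For a constant $r\ge1$, define

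$$[\phi]_t=\max_{|x|_\infty\le rt}\big(t|\nabla\phi(x)|+t^2|\nabla^2\phi(x)|\big),\qquad|\phi|_t=|\phi(0)|+[\phi]_t.$$

On a square of side $\asymp t$, any function $g$ obeys the Sobolev bound

$$\max|g|\lesssim\sum_{j\le2}t^j\,{\rm average}\,|\nabla^jg|. \tag{B3}$$

So all moments of $[\phi_t]_t$ are bounded. The same is true of $[\zeta]_s$ when $\zeta$ is Gaussian with covariance $C_{s,t}$.

### B.2 The perturbation series

Define $e^{-V_t}=\mathbb E_{1,t}\prod_x(1+2y\cos\phi(x))$, and the force $U_t(x)=\partial V_t/\partial\phi(x)$. It obeys Polchinski's equation [17],

$$\partial_tU=\tfrac12\Delta_tU-DU[\dot C_tU].$$

Here $\Delta_t=\sum_{v,v'}\dot C_t(v-v')\partial_{\phi(v)}\partial_{\phi(v')}$, and $DG[\xi]$ is the derivative of $G$ along $\xi$. The formal solution is $\sum_ny^nF^{(n)}_t$, where

$$F^{(n)}_t(x)=\mathbb E_{1,t}\big[2\sin\phi(x)\,(-2\cos\phi(x))^{n-1}\big]-\sum_{j+k=n}\int_1^t\mathbb E_{s,t}\,DF_s^{(j)}(x)\big[\dot C_sF^{(k)}_s\big]\,ds. \tag{B4}$$

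Call a trigonometric polynomial of bounded degree *admissible* if it is odd in $\phi$ and invariant under $\phi(x)\to\phi(-x)$. By induction, $F^{(n)}_t(0)$ and the sources in (B4) at $x=0$ are admissible. Also, $F_t^{(n)}(0)$ depends only on the sites $|x|_\infty\le(n-1)t$.

Say that a function $G$ of the field in $|x|_\infty\le rt$ has *size $g$ at scale $t$* if, for some $k$ and every $h$,

$$|G(\phi)|\le K_h\,g\,(1+[\phi]_t)^k\quad\text{for all complex $\phi$ with }|{\rm Im}\,\phi|_t\le h.$$

The constants $r$, $k$ and $K_h$ may depend on the order $n$, but not on the scale. Enlarging $r$ preserves the property. Cauchy's formula then gives

$$|DG(\phi)[\xi]|\lesssim g\,(1+[\phi]_t)^k\,|\xi|_t. \tag{B5}$$

**Lemma 1.** *If $G$ is admissible and has size 1 at scale $s$, then $\mathbb E_{s,t}G$ has size $(s/t)^\alpha$ at scale $t$.*

*Proof.* Split $G$ into finitely many components $G_j$ with $G_j(\phi+\theta)=e^{ij\theta}G_j(\phi)$. Each is a Fourier average over real constant shifts, so each has size 1. Write $C=C_{s,t}$.

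For $j\ne0$ we use a complex translation, as in [9, 18]. With $\sigma={\rm sgn}\,j$,

$$\mathbb E\,G_j(\phi+\zeta)=e^{-(|j|-\frac12)C(0)}\,\mathbb E\Big[e^{-i\sigma\zeta(0)}\,G_j\big(\phi+\zeta+i\sigma(C(\cdot)-C(0))\big)\Big].$$

By (B1), $|C(\cdot)-C(0)|_s\lesssim1$ and $e^{-C(0)/2}\lesssim(s/t)^\alpha$. This gives the claim for $j\neq0$.

For $j=0$, the function $\bar G=\mathbb E_{s,t}G_0$ has size 1 at scale $s$. It is admissible and invariant under constant shifts. Reflection and oddness give $\bar G(a\cdot x)=\bar G(-a\cdot x)=-\bar G(a\cdot x)$, so $\bar G$ vanishes on affine fields.

Write $\phi$ as its affine Taylor polynomial at the origin plus a remainder $\xi$. Then $|\xi|_s\lesssim(s/t)^2[\phi]_t$. Applying (B5) along the segment between the affine field and $\phi$ shows that $\bar G$ has size $(s/t)^2$ at scale $t$, with $k$ increased by one. This suffices because $\alpha<2$. ∎

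**Lemma 2.** *At scale $t$, $F_t^{(n)}(0)$ has size $t^{n/\nu-2}$, and $DF_t^{(j)}(0)[\dot C_tF_t^{(k)}]$ has size $t^{(j+k)/\nu-3}$.*

*Proof.* By (B1) and the finite range, $|\dot C_tF|_t\lesssim t\max|F(v)|$, where the maximum is over $|v|\lesssim t$. With (B5), the first assertion at orders $j$ and $k$ thus implies the second. Lemma 1 now bounds (B4) by

$$t^{-\alpha}+\int_1^ts^{n/\nu-3}(s/t)^\alpha\,ds\lesssim t^{n/\nu-2}.$$

The integral occurs only for $n\ge2$, where its exponent $(n-1)/\nu-1$ exceeds $-1$. Induction completes the proof. ∎

### B.3 The remainder

Fix an integer $N>4\nu$. Put

$$F_t=\sum_{n\le N}y^nF^{(n)}_t,\qquad R_t=U_t-F_t,\qquad z_t=yt^{1/\nu}=(mt)^{1/\nu}\le1.$$

Functions with index $t$ are now evaluated at $\phi_t$. Define $\mathcal L_sG=\partial_sG-\frac12\Delta_sG+DG[\dot C_sU_s]$. We have $\langle G_s|\phi_t\rangle=e^{V_t}\mathbb E_{s,t}[G_se^{-V_s}]$. Differentiating this in $s$ gives, for smooth periodic $G$,

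$$G_t-\langle G_1|\phi_t\rangle=\int_1^t\langle\mathcal L_sG_s|\phi_t\rangle\,ds. \tag{B6}$$

Also $U_t=\langle U_1|\phi_t\rangle$.

**Lemma 3.** *For $1\le t\le1/m$ and finite $p$,*

$$\|R_t(x)\|_p\lesssim z_t^{N+1}t^{-2},\qquad\|\mathcal L_tF_t(x)\|_p\lesssim z_t^{N+1}t^{-3},\qquad\|U_t(x)\|_p\lesssim z_tt^{-2}.$$

*Proof.* Let $a(t)=\|R_t(0)\|_p$, so that $a(1)\lesssim y^{N+1}$. By construction,

$$\mathcal L_sF_s=\sum_{j,k\le N<j+k}y^{j+k}DF_s^{(j)}[\dot C_sF_s^{(k)}]+DF_s[\dot C_sR_s].$$

By Lemma 2, the sum has $L^p$ norm $O(z_s^{N+1}s^{-3})$. The last term is $O(z_ss^{-2}XY)$, where $X$ is a fixed power of $1+[\phi_s]_s$ and $Y=|\dot C_sR_s|_s$. All moments of $X$ are bounded. We need two bounds on $Y$.

The first is $\|Y\|_p\lesssim s\,a(s)$. It follows from (B1) and translation invariance.

The second is $\|Y\|_{p'}\lesssim1/s$ for every finite $p'$. The contribution of $F_s$ obeys this by Lemma 2. For $s\le2$, so does that of $U_s$, because $|U_s|\lesssim y$. For $s\ge2$, Gaussian integration by parts gives

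$$\sum_vg(v)U_s(v)=-\big\langle(C_{1,s}^{-1}g,\ \phi_1-\phi_s)\,\big|\,\phi_s\big\rangle.$$

By (7) and (B1), the $L^{p'}$ norm of this is at most a constant times

$$(g,C_{1,s}^{-1}g)^{1/2}\lesssim\|\nabla g\|_{\ell^2}+s^{-1}\|g\|_{\ell^2}.$$

Taking $g=\nabla^j\dot C_s(x-\cdot)$ gives $\|\nabla^j\dot C_sU_s(x)\|_{p'}\lesssim s^{-1-j}$. The second bound now follows from (B3).

Splitting according to whether $X\le z_s^{-1/2}$, we obtain

$$\|XY\|_p\le z_s^{-1/2}\|Y\|_p+z_s^N\|X^{2N+1}Y\|_p\lesssim z_s^{-1/2}s\,a(s)+z_s^N/s.$$

Therefore

$$\|\mathcal L_sF_s\|_p\lesssim z_s^{N+1}s^{-3}+z_s^{1/2}a(s)/s.$$

Apply (B6) to $F$ and subtract the result from $U_t=\langle U_1|\phi_t\rangle$. Since $(N+1)/\nu>2$,

$$a(t)\lesssim z_t^{N+1}t^{-2}+\int_1^tz_s^{1/2}a(s)\,\frac{ds}s.$$

The first term increases with $t$, and $\int_1^{1/m}z_s^{1/2}\,ds/s\le2\nu$. Gronwall's inequality gives the first bound of the lemma. The other two follow from it and Lemma 2. ∎

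### B.4 Proof of Theorem 3

Set $t=\max(1,|x|_\infty/2N)$ and $\tau=(|x|/m)^{1/2}$, so that $t\le|x|\le\tau\le1/m$.

For $1\le s<t$, the functions $F_s(0)$ and $F_s(x)$ depend on regions farther apart than the range of $\dot C_s$. So $\mathcal L_s$ acts on their product by the Leibniz rule. Eqs. (6) and (B6), Lemma 3 and the inequality $(N+2)/\nu>4$ give

$$-\Sigma(x)=\langle F_t(0)F_t(x)\rangle+O(z_t^{N+2}t^{-4}).$$

By Lemma 2, $F_t(v)=2ye^{-C_{1,t}(0)/2}\sin\phi_t(v)$ up to an error $O(z_t^2t^{-2})$ in $L^2$. Let $\sigma_\pm$ denote a unit charge at $0$ together with a charge $\pm1$ at $x$. Put

$$g_\pm(s)=e^{-(\sigma_\pm,C_{1,s}\sigma_\pm)/2}\,\langle\cos(\sigma_\pm,\phi_s)\rangle.$$

Since $C_{1,t}(x)=0$ and $z_t^2t^{-4}=y^2t^{-2\alpha}$,

$$-\Sigma(x)=2y^2\big[g_-(t)-g_+(t)+O(z_tt^{-2\alpha})\big]. \tag{B7}$$

The functions averaged in $g_\pm$ are annihilated by $\partial_s-\frac12\Delta_s$. For $s\ge t$, Eq. (B6) and Lemma 3 therefore give

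$$|g_\pm'(s)|\lesssim t^{-2\alpha}\|\dot C_sU_s(0)\|_1\lesssim t^{-2\alpha}z_s/s.$$

So we may replace $g_\pm(t)$ by $g_\pm(\tau)$, with error $O(z_\tau t^{-2\alpha})$.

By (B1), $(\sigma_-,\dot C_s\sigma_-)\lesssim|x|^2s^{-3}$, and hence $(\sigma_+,\dot C_s\sigma_+)=4\dot C_s(0)+O(|x|^2s^{-3})$. By (B2), $\langle(\sigma_-,\phi_\tau)^2\rangle\lesssim|x|^2/\tau^2$. It follows that

$$|g_+(\tau)|\lesssim t^{-2\alpha}(t/\tau)^{4\alpha},\qquad g_-(\tau)=B(x)\big[1+O(|x|^2/\tau^2)\big].$$

Finally, $B(x)\asymp t^{-2\alpha}$, $z_\tau=(m|x|)^{1-\alpha/2}$ and $|x|^2/\tau^2=m|x|$. Substituting in (B7) proves (12). Every constant used is uniform for $\alpha$ in compact subsets of $(0,2)$. ∎

## Appendix C. Upper bounds on the structure factor

Eq. (13) is a convolution, $\bar\Sigma(q)=\sum_kK(k)\hat\Sigma(q+k)$. By Poisson summation, $K$ is a probability distribution with $K(k)\lesssim(mL)^{-2}(1+|k|/m)^{-5}$. Since $\chi\le1$, we have $0\le\bar\Sigma(0)\lesssim m^2$. Subtracting $\bar\Sigma(0)$ and using Theorem 3,

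$$\bar\Sigma(q)=O(m^2)+2y^2\sum_{0<|x|\le1/m}(1-\cos q\cdot x)B(x)\big[1+O((m|x|)^\delta)\big]. \tag{C1}$$

For $|q|\ge m$, split the sum at $|x|=1/|q|$ and use $y^2m^{2\alpha-2}=m^2$. This gives

$$\bar\Sigma(q)=\begin{cases}O(m^2),&\alpha<1,\\ 4\pi r_0^2y^2\ln(|q|/m)+O(m^2),&\alpha=1,\\ 2y^2\Phi(q)\big[1+O\big((m/|q|)^{\min(\delta,\alpha-1)}\big)\big],&\alpha>1.\end{cases} \tag{C2}$$

For $\alpha=1$, the oscillating part of the sum over $|x|>1/|q|$ is $O(1)$, by summation by parts. For $\alpha>1$ we have used $\Phi(q)\asymp|q|^{2\alpha-2}$, whose lower half follows from (D3) below.

We now remove the smoothing. By symmetry take $q\in[0,\pi]^2$. Let $\eta\in[m,\pi/4]$ be a torus wavenumber. Keeping only the terms with $|k|_\infty\le\eta$ and applying (A1),

$$\bar\Sigma\big(q+(\eta,\eta)\big)\ge\big[1-O(\eta^2+m/\eta)\big]\,\hat\Sigma(q). \tag{C3}$$

Choosing $\eta$ to be a large fixed multiple of $m$ gives the upper bound of Theorem 1 for $|q|\ge m$. For $|q|\le m$ that bound follows from $\chi\le1$.

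When $|q|/m$ is large, choosing $\eta\asymp\sqrt{m|q|}$ gives the upper bounds in (9) and (11). For (9) we use that $\sqrt\Phi$ is subadditive, because $1-\cos\theta=\frac12|1-e^{i\theta}|^2$. The shift therefore changes $\Phi(q)$ by a relative amount $O((\eta/|q|)^{\alpha-1})$. For bounded $|q|/m$, Eq. (9) follows from Theorem 1.

Eq. (10) follows from (9) and (5), because $|q|^{2-2\alpha}\Phi(q)$ is a Riemann sum for $r_0^{2\alpha}$ times

$$\int_{\mathbb R^2}\frac{1-\cos x_1}{|x|^{2\alpha}}\,d^2x=\frac{\pi\,4^{1-\alpha}\,\Gamma(2-\alpha)}{(\alpha-1)\,\Gamma(\alpha)}.$$

## Appendix D. Lower bounds on the structure factor

**Lemma 4.** *Let $\ell_0\ge1$ be a power of 2, let $M\ge4$, and let $\ell$ be an integer with $M^2\ell_0\le\ell\le1/m$. Then for every $q$,*

$$\hat\Sigma(q)\ge(1-\varepsilon)\,2y^2\sum_{2\ell_0-1\le|x|_\infty\le\ell/M^2}(1-\cos q\cdot x)B(x), \tag{D1}$$

*where $\varepsilon\lesssim M^{-1}+(m\ell)^\delta+(\ell/\ell_0)^2f(1/(m\ell_0))$.*

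*Proof.* **Conditioning.** Place $\lfloor L/\ell\rfloor^2$ disjoint boxes of side $\ell$ on the torus. Condition on the flux through every bond that is not internal to a box. The weight (1) and Gauss' law are local, so the boxes become independent. For a box $\Omega$, let $W_\Omega$ be $\sum_{v\in\Omega}e^{iq\cdot v}\rho_v$ minus its conditional mean. The law of total variance gives

$$L^2\hat\Sigma(q)\ge\sum_\Omega\langle|W_\Omega|^2\rangle. \tag{D2}$$

**Inserting a dipole.** Take $x$ in the range of (D1), and consider charges $+1$ at $v$ and $-1$ at $v+x$. On $\mathbb Z^2$ their electrostatic flux $e^\infty$ satisfies $\exp(-b\|e^\infty\|^2/2)=B(x)$.

At distance $d\ge4|x|$ we have $e^\infty=O(|x|/d^2)$, by (5). There it is the curl of a single-valued stream function of size $O(|x|/d)$. Cut off this stream function smoothly between $d=M|x|$ and $d=2M|x|$, and call the resulting flux $e$.

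The difference $e-e^\infty$ is divergence free, and so orthogonal to $e^\infty$. Hence $\|e\|^2=\|e^\infty\|^2+O(M^{-2})$. For all but a fraction $O(1/M)$ of the sites $v\in\Omega$, the flux $e$ is supported on bonds internal to $\Omega$. We use only those $v$.

If both sites are empty, the map $\mathcal E\mapsto\mathcal E+e$ multiplies the weight (1) by

$$y^2e^{-b\|e\|^2/2}e^{-w},\qquad w=b\,(e,\mathcal E).$$

It also adds $\Delta=e^{iq\cdot v}-e^{iq\cdot(v+x)}$ to $W_\Omega$.

For large $L$, the divergence-free part of $\mathcal E$ contributes $O(M^{-2})$ to $\langle w^2\rangle$. Appendix C gives $\chi(k)\lesssim(m/|k|)^\delta$, so the longitudinal part contributes

$$bL^{-2}\sum_{k\ne0}|1-e^{ik\cdot x}|^2\,\frac{\chi(k)}{\lambda(k)}\lesssim(m|x|)^\delta.$$

**Making the insertion recognisable.** For a dyadic square $Q$ of side $r$, let $g_Q(\cdot)=(1-{\rm dist}_\infty(\cdot,Q)/r)_+$. Call $\rho$ *good* for $(v,x)$ if $|(\rho,g_Q)|<1/2$ for

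- every $Q$ of side $r\le\ell_0$ within distance $4r$ of $v$ or $v+x$, and
- every $Q$ of side $\ell_0$ that meets $\Omega$.

The case $r=1$ forces both sites to be empty.

The upper bound of Theorem 1 implies $\hat\Sigma(k)\lesssim f(1/(mr))\,(r^{-2}+|k|^2)$. Since $\|g_Q\|^2\lesssim r^2$ and $\|\nabla g_Q\|^2\lesssim1$, it follows that $\langle(\rho,g_Q)^2\rangle\lesssim f(1/(mr))$. These bounds sum geometrically over dyadic $r\le\ell_0$. By Chebyshev's inequality, $\rho$ is good except with probability $O((\ell/\ell_0)^2f(1/(m\ell_0)))$.

We claim that different pairs $(v,x)$ map their good configurations to disjoint sets. Suppose that inserting $(v,x)$ into $\rho$ and $(v',x')$ into $\rho'$ gives the same charges, with both configurations good and $v\ne v'$.

Let $r\le\ell_0$ be the largest power of 2 with $2r-1\le|v-v'|_\infty$. Let $Q$ be the dyadic square of side $r$ containing $v$. Then $g_Q(v)=1$ and $g_Q(v')=g_Q(v+x)=0$, so

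$$(\rho'-\rho,g_Q)=1+g_Q(v'+x')\ge1.$$

But $Q$ is tested in both configurations, since either $r=\ell_0$ or $|v-v'|_\infty<4r$. This contradicts goodness. The same argument applied to the negative charges shows that $v+x=v'+x'$. The claim follows.

**Conclusion.** By disjointness,

$$\langle|W_\Omega|^2\rangle\ge\sum_{v,x}y^2e^{-b\|e\|^2/2}\big\langle\mathbf 1_{\rm good}\,e^{-w}|W_\Omega+\Delta|^2\big\rangle.$$

The symmetry $\mathcal E\to-\mathcal E$ preserves goodness and reverses both $w$ and $W_\Omega$. By the Cauchy–Schwarz inequality,

$$\tfrac12\big(e^{-w}|\Delta+W_\Omega|^2+e^{w}|\Delta-W_\Omega|^2\big)\ge\frac{|\Delta|^2}{\cosh w}\ge|\Delta|^2\big(1-\tfrac12w^2\big).$$

Each average is thus at least $|\Delta|^2[1-P(\text{not good})-\frac12\langle w^2\rangle]$. Since $|\Delta|^2=2(1-\cos q\cdot x)$, substitution in (D2) proves (D1). ∎

It remains to choose the parameters. Summing geometric series along the axis of the larger component of $q$ gives, for integers $d\ge1$,

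$$\sum_{d\le|x|_\infty\le4d}(1-\cos q\cdot x)B(x)\gtrsim d^{2-2\alpha}\min(1,|q|^2d^2). \tag{D3}$$

*Theorem 1.* Take $M$ to be a large constant and $\ell=8M^2\ell_0$. There is a small $c>0$ such that $\varepsilon\le1/2$ whenever $\ell_0\le c/m$. Then (D1) and (D3) give

$$\hat\Sigma(q)\gtrsim y^2\ell_0^{2-2\alpha}\min(1,|q|^2\ell_0^2).$$

Choose $\ell_0\asymp\min(1/|q|,1/m)$ if $\alpha>1$, and $\ell_0\asymp1/m$ if $\alpha\le1$. This is the required lower bound, except when $\alpha=1$ and $|q|/m$ is large. That case follows from Theorem 2(b).

*Theorem 2(a).* For large $|q|/m$, take $M=(|q|/m)^{1/(10\nu)}$ and $\ell=\lceil M^3/|q|\rceil$. Let $\ell_0$ be the largest power of 2 not exceeding $\max(1,1/(M|q|))$. Then $(\ell/\ell_0)^2\lesssim M^8$ and $f(1/(m\ell_0))\lesssim M^{-20}$, so $\varepsilon$ is bounded by a positive power of $m/|q|$. The terms of $\Phi(q)$ omitted from (D1) have relative weight $O(M^{2\alpha-4}+M^{2-2\alpha})$. This proves the lower bound in (9).

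*Theorem 2(b).* Take $M=\ln(|q|/m)$, $\ell_0\asymp1/|q|$ and $\ell=\lfloor1/(mM)\rfloor$. Then $\varepsilon\lesssim M^{-\delta}$. The sum in (D1) equals $2\pi r_0^2\ln(|q|/m)+O(\ln M)$, which proves the lower bound in (11). ∎

## Appendix E. Other ensembles

Let $J$ be an even, finitely supported kernel, and put $\mathcal J=\sum_{v,v'}J(v-v')\rho_v\rho_{v'}$. Tilting the grand canonical measure by $e^{\theta\mathcal J}$ subtracts $2\theta J$ from the covariance of $\phi$. We put this change entirely into $C_{1/m,\infty}$.

The symbol of $C_{1/m,\infty}$ has a positive lower bound independent of $L$, because the analytic function $\varphi$ cannot vanish on a half-line. So for small $|\theta|$, depending on $y$ and $J$ but not on $L$, the tilted covariance is positive and (B2) still holds.

Appendix B used nothing else about the top-scale field apart from translation invariance. Thus (12) holds in the tilted measure $\langle\cdot\rangle_\theta$, with constants independent of $J$. Eq. (7) also gives $\hat\Sigma\le2\lambda/b$ there, and hence $\bar\Sigma(0)\lesssim m^2$.

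Let $\langle\cdot\rangle'$ be an ensemble as in Theorem 4. Jensen's inequality, the bound on the density, and convexity in $\theta$ give in turn

$$\theta\langle\mathcal J\rangle'\le\ln\langle e^{\theta\mathcal J}\rangle'\le\ln\langle e^{\theta\mathcal J}\rangle+o(L^2)\le\theta\langle\mathcal J\rangle_\theta+o(L^2).$$

Taking $J$ supported on $\{\pm x\}$, with both signs of $\theta$, transfers (12) to the new ensemble. Taking $J=\psi(m\,\cdot)$ transfers the bound $\bar\Sigma(0)\lesssim m^2$. Only finitely many kernels are involved, so the $o(L^2)$ terms are absorbed for large $L$. These two facts are all that (C1) and (C2) require, and Theorem 4 follows. ∎
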